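\documentclass[a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tp}{^{\top}}

\begin{document}

\title{Invisibility cloaks at arbitrarily low dielectric contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

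\begin{abstract}
We study cloaking for the full time-harmonic Maxwell equations in three dimensions. We prove that any isotropic, non-magnetic, lossless dielectric of relative permittivity larger than one, however close to one, can be arranged in vacuum around any passive object so that, at a prescribed frequency, the far-field pattern is as small as desired. The estimate is uniform in the directions of incidence and observation and in the polarisation. The object may be absorbing, magnetic, conducting or non-reciprocal. The cloak is made of finitely many nested whispering-gallery resonators. Each of them is almost invisible by itself and performs one step of Gaussian elimination on the scattering operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Hiding an object from electromagnetic waves by surrounding it with a suitable medium is one of the main goals in the design of metamaterials. The best known strategy is transformation optics \cite{GLU,PSS,Leo,GKLU07}, in which a point is blown up into the region to be hidden. The resulting cloak is perfect, but its permittivity and permeability are anisotropic and singular. Ordinary transparent materials, in contrast, are isotropic and non-magnetic, and their refractive index is larger than one. It is natural to ask whether such a material can cloak an object from all directions and, if so, how much contrast is needed. Exact invisibility is excluded for smooth compactly supported isotropic permittivities \cite{CP}, so the question concerns cloaking to arbitrary accuracy.

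Approximate cloaks have been analysed in depth. The singular transformation can be regularised \cite{KSVW,BL,NT}, its accuracy can be enhanced by multilayered structures with vanishing scattering coefficients \cite{AKLLY}, and its anisotropy can be removed by homogenisation \cite{GKLU11,GT}. In these schemes the contrast tends to infinity as the error tends to zero. Indeed, for cloaks based on a transformation, a bound on the refractive index implies a lower bound on the effective cross-section \cite{HOJJ}. With ordinary dielectrics, numerical optimisation has produced cloaks for restricted sets of incident directions \cite{AS}, and inclusions that are invisible for finitely many directions have been constructed for the Helmholtz equation \cite{BCN}. The difficulty of omnidirectional cloaking with isotropic media is discussed in \cite{ULS}, and the bounds of \cite{JGCS} for cloaks of a given volume favour a high contrast. To the best of our knowledge, it was not known whether some fixed dielectric suffices to cloak every object to arbitrary accuracy.

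In this work, we show that every lossless dielectric suffices. Given a frequency, a relative permittivity $\eps_*>1$, a passive object and a tolerance $\delta>0$, we construct a finite union of cubes $D$ outside the object with the following property. If $D$ is filled with the dielectric, then the far-field pattern of every plane wave of unit amplitude is at most $\delta$ in every direction (Theorem~\ref{thm:main}). Thus there is no contrast threshold for cloaking. The price is paid in size and in bandwidth, for which we obtain no useful estimates.

The difficulty is that a weak cloak has to be large, so that it interacts with many more spherical waves than the object it is meant to hide. We overcome this with a weak radial medium, of index at least one, which is almost transparent to all spherical waves except those of one very large angular momentum, for which it has an exponentially narrow resonance. It comes from a Darboux transformation in the angular momentum. Such transformations and transparent potentials are classical in fixed-energy inverse scattering for the Schr\"odinger equation \cite{Sab,LF,BSPS}. Here we need both polarisations to be transparent for an almost isotropic permittivity. A tiny non-radial perturbation then couples one resonant mode to one prescribed outgoing wave. This changes the scattering operator by a rank reduction of Wedderburn type \cite{Wed}, and finitely many such reductions make it small. As in \cite{GKLU11,GT}, we use homogenisation to pass to isotropic materials.

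The paper is organised as follows. Section~\ref{sec:prelim} contains the setting and some facts on radial media. In Section~\ref{sec:hom}, we describe the permittivities that can be emulated with the given dielectric. Section~\ref{sec:resonator} is devoted to the invisible resonator. In Section~\ref{sec:rank}, we compute its effect on an enclosed object by reduction to a finite-dimensional system. Finally, the cloak is assembled in Section~\ref{sec:cloak}.

\section{Problem statement and preliminaries}\label{sec:prelim}
\subsection{Problem formulation}
We fix the frequency and choose units in which the permittivity, the permeability and the wave number of the vacuum are equal to one. We write $B_r$ for the open ball of radius $r$ about the origin, $r=|x|$ and $\hat x=x/r$. The dot product and the transpose $\top$ involve no complex conjugation. For matrices and operators, $\Re X=(X+X^*)/2$ and $\Im X=(X-X^*)/(2i)$.

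Let $O$ be a compact perfect conductor, possibly empty, with Lipschitz boundary and connected complement. Let $\eps$ and $\mu$ be bounded measurable complex $3\times3$ matrix functions on $\R^3\setminus O$, equal to $I$ outside a bounded set. We assume that $\Re\eps$ and $\Re\mu$ are uniformly positive and that $\Im\eps,\Im\mu\ge0$. The electric field generated by a current $J$ satisfies
\begin{equation}\label{eq:maxwell}
\curl\mu^{-1}\curl E-\eps E=J\quad\text{in }\R^3\setminus O,
\end{equation}
and its tangential trace vanishes on $\partial O$. A field is \emph{outgoing} if it satisfies the Silver--M\"uller condition.

\begin{definition}
The triple $(O,\eps,\mu)$ is an \emph{object} if the only outgoing solution of \eqref{eq:maxwell} with $J=0$ is zero. It \emph{lies in} $B_a$ if $O$ and the supports of $\eps-I$ and $\mu-I$ are compact subsets of $B_a$.
\end{definition}

Uniqueness holds under the usual piecewise regularity assumptions \cite{BCT}. By the Fredholm alternative \cite{Monk,Pic}, it implies that \eqref{eq:maxwell} has an outgoing solution in $H_{\rm loc}(\curl)$, depending continuously on the compactly supported current $J\in L^2$. To \emph{coat} an object means to change $\eps$ in a bounded part of the vacuum outside a ball in which it lies.

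For unit vectors $d\in\R^3$ and $E_0\in\mathbb C^3$ with $d\cdot E_0=0$, the far-field pattern $E^\infty$ is defined by the expansion of the total field,
\[
E(x)=E_0e^{id\cdot x}+\frac{e^{ir}}{r}E^\infty(\hat x;d,E_0)+\BO(r^{-2}).
\]
We fix $\eps_*>1$ once and for all. Our aim is to make $\sup|E^\infty|$ small by a coating whose permittivity takes only the values $1$ and $\eps_*$.

\subsection{Radial media}
Let $Y_{lm}$ be real orthonormal spherical harmonics, with the usual dependence on the azimuth. For $l\ge1$, we set $\lambda=\lambda_l=l(l+1)$, $\mathbf U_{lm}=\lambda^{-1/2}\nabla_{S^2}Y_{lm}$ and $\mathbf V_{lm}=\hat x\times\mathbf U_{lm}$. A \emph{channel} $n$ consists of a pair $(l,m)$ and a polarisation, TE or TM.

Consider $\mu=I$ and a real radial permittivity $\eps=\eps_r\,\hat x\otimes\hat x+\eps_t(I-\hat x\otimes\hat x)$. The solutions of \eqref{eq:maxwell} with $J=0$ in channel $n$ are
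\begin{align}
\text{TE:}\quad&E_n[u]=\frac ur\mathbf V_{lm},&&u^{[1]}=u',&&(u^{[1]})'=\Big(\frac{\lambda}{r^2}-\eps_t\Big)u,\label{eq:TE}\\
\text{TM:}\quad&E_n[u]=-\frac{\sqrt\lambda\,u}{\eps_rr^2}Y_{lm}\hat x-\frac{u^{[1]}}r\mathbf U_{lm},&&u^{[1]}=\frac{u'}{\eps_t},&&(u^{[1]})'=\Big(\frac{\lambda}{\eps_rr^2}-1\Big)u.\label{eq:TM}
\end{align}
In both cases we write the equation as $u'=\hat\eps u^{[1]}$, $(u^{[1]})'=qu$. The Cauchy data $[u]=(u,u^{[1]})$ are continuous, and the Wronskian $W(u,v)=uv^{[1]}-u^{[1]}v$ is constant.

In vacuum, the regular and outgoing solutions are $\psi_l=rj_l(r)$ and $\xi_l=irh^{(1)}_l(r)$, with $\Im\xi_l=\psi_l$ and $W(\xi_l,\psi_l)=1$. Suppose that the medium is vacuum near the origin and near infinity. Let $u$ be the solution equal to $\psi_l$ near the origin, and $v$ the one equal to $\xi_l$ near infinity. Then $W(v,u)\neq0$, because $u$ is real and $\Im(\bar vv^{[1]})=1$. The outgoing resolvent $G$ preserves the channels, and in channel $n$ it is given by \cite[Chapter 7]{Chew}
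\begin{equation}\label{eq:green}
GJ=\frac{1}{W(v,u)}\Big(E_n[v]\int_{|y|<r}E_n[u]\cdot J+E_n[u]\int_{|y|>r}E_n[v]\cdot J\Big)-\frac{\hat x\cdot J}{\eps_r}\hat x.
\end{equation}
We say that $G$ has the \emph{kernel} $u(r_<)v(r_>)/W(v,u)$. On the remaining fields, which are of the form $j(r)\hat x$, only the last term is present. The resolvent of the vacuum is denoted by $G_0$. It is bounded on $L^2(B_r)$ for every $r$.

\begin{lemma}\label{lem:bessel}
The function $M_l=|\xi_l|$ is non-increasing, $M_l\ge1$ and $|M_l'|\le lM_l/r$. For $r\ge1$,
\[
|[\xi_l]|\le(l+2)M_l,\qquad|[\psi_l]|\le\frac{r+l+1}{M_l},\qquad\|E_n[\psi_l]\|_{L^2(B_r)}\le\frac{2\sqrt r\,(r+l+1)}{M_l(r)}.
\]
If $\lambda_l/r^2\ge1+\gamma^2$ on $[r_1,r_2]$, then $M_l(r_1)\ge M_l(r_2)\cosh(\gamma(r_2-r_1))$.
\end{lemma}
\begin{proof}
The function $M_l^2$ is a polynomial of degree $l$ in $r^{-2}$ with positive coefficients and constant term one \cite[\S10.49]{DLMF}. This gives the first assertions. Write $\xi_l=M_le^{i\vartheta}$. Then $\vartheta(0)=0$ and $\vartheta'=M_l^{-2}$ is increasing, so $\vartheta\le rM_l^{-2}$. Hence $|\psi_l|\le r/M_l$, $|\psi_l'|\le(l+1)/M_l$ and $|\xi_l'|\le(l/r)M_l+M_l^{-1}$ for all $r>0$. The last assertion follows from $M_l''\ge(\lambda_l/r^2-1)M_l$ and $M_l'\le0$.
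\end{proof}

In particular, for fixed $r_1<r_2$ there is $c>0$ such that $M_l(r_1)\ge e^{cl}M_l(r_2)$ for large $l$. The next lemma will be used to match solutions across interfaces.

\begin{lemma}\label{lem:match}
Assume that $q>0$ on an interval with end points $r_0$ and $r_1$, in either order. Let $y_\pm$ be solutions with $|W(y_+,y_-)|=1$ and $|[y_\pm]|\le N\omega^{\pm1}$, where $N\ge1$ and $\omega$ is a positive continuous function with $\omega(r_1)\ge2N^2\omega(r_0)$. Let $y=c_+y_++c_-y_-$ satisfy $(r_1-r_0)\Re(\bar yy^{[1]})(r_0)\ge0$, and put $Y=|[y](r_0)|$. Then
\[
|c_-|\le NY\omega(r_0),\qquad|c_+|\ge\frac{Y}{4N^3\omega(r_0)}.
\]
\end{lemma}
\begin{proof}
The first bound follows from $|c_-|=|W(y_+,y)|$. Since
\[
\Re(\bar yy^{[1]})'=\hat\eps|y^{[1]}|^2+q|y|^2\ge0,\qquad(|[y]|^2)'=2(\hat\eps+q)\Re(\bar yy^{[1]}),
\]
we have $|[y]|\ge Y$ on the whole interval. At a point where $\omega=2N^2\omega(r_0)$, this gives $Y\le2N^3\omega(r_0)|c_+|+Y/2$.
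\end{proof}

\subsection{The scattering operator}
Let $\ell^2$ be the space of square summable sequences indexed by the channels, and let $\Lambda=\diag((1+l)^2)$. We set $\U f=\sum_nf_nE_n[\psi_l]$. By Lemma~\ref{lem:bessel}, $\U\Lambda^j$ is compact from $\ell^2$ to $L^2(B_r)$ for all $j$ and $r$. Outside a ball containing the support of $J$, we have $G_0J=\sum_n(\U\tp J)_nE_n[\xi_l]$.

\begin{definition}
The \emph{scattering operator} $T$ of an object is defined by requiring that the total field with incident part $\U f$ be equal to $\U f+\sum_n(Tf)_nE_n[\xi_l]$ for large $r$. We write $\|T\|_*=\|\Lambda T\Lambda\|$.
\end{definition}

By Poynting's theorem $I+2iT$ is a contraction, so $\Im T\ge0$. The coefficients of degree $l$ of a unit plane wave have squared norm $\BO(l)$, and $\sum_m(|\mathbf U_{lm}|^2+|\mathbf V_{lm}|^2)=\BO(l)$ pointwise. As $\sum_ll(1+l)^{-4}<\infty$, we obtain
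\begin{equation}\label{eq:far}
\sup_{\hat x,d,E_0}|E^\infty(\hat x;d,E_0)|\le C\|T\|_*
\end{equation}
with an absolute constant $C$. A standard cut-off argument replaces the object by a current.

\begin{lemma}\label{lem:box}
For an object lying in $B_a$, there is a bounded operator $Z$ on $L^2(B_a)$ with the following property. Let the object be coated with a permittivity $\eps_c$ equal to $I$ on $B_{2a}$, and let $E$ be a total field with incident part $\U f$. Then $E$ can be modified inside $B_a$ in such a way that
\[
\curl\curl E-\eps_cE=J_o\quad\text{in }\R^3,\qquad J_o=Z\big((E-G_0J_o)|_{B_a}\big).
\]
In particular, the scattering operator of the uncoated object is $T=\U\tp Z\U$.
\end{lemma}
\begin{proof}
The field $E^{\rm in}=\U f+G_0(\eps_c-I)E$ solves the vacuum equation in $B_{2a}$, and $E^{s}=E-E^{\rm in}$ is the outgoing field scattered from it by the uncoated object. Let $\chi\in C_c^\infty(B_a)$ be equal to one near a closed ball containing the object. Then $E^s+\chi E^{\rm in}$ is the outgoing solution of \eqref{eq:maxwell} with current $[\curl\curl,\chi]E^{\rm in}$. By well-posedness and interior regularity in vacuum,
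\[
J_o:=(\curl\curl-1)\big((1-\chi)E^s\big)
\]
is supported in $B_a$ and depends linearly and boundedly on $E^{\rm in}|_{B_a}$. This defines $Z$ on the closed subspace of vacuum solutions, and we extend it by zero on the orthogonal complement. The modified field is $E^{\rm in}+(1-\chi)E^s=E^{\rm in}+G_0J_o$.
\end{proof}

\section{Admissible permittivities}\label{sec:hom}
In this section, we show that weak and almost isotropic permittivities can be emulated by the given dielectric. We use three facts on H-convergence, for which we refer to \cite{MT} and \cite[Chapters 1 and 2]{All}.
\begin{enumerate}
\item[(H1)] Let $0<\theta<1$, and let $N\ge0$ be a real symmetric matrix of trace one. The matrix $M$ defined by $\theta(M-I)^{-1}=(\eps_*-1)^{-1}I+(1-\theta)N$ is the effective tensor of a sequential laminate of the phases $1$ and $\eps_*$.
\item[(H2)] A measurable matrix field on a bounded open set whose values are such tensors is the H-limit of permittivities $1+(\eps_*-1)\mathbf 1_{D_j}$. H-convergence is local, metrisable and implied by convergence almost everywhere. Hence the sets $D_j$ can be taken to be finite unions of cubes.
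\item[(H3)] If $\eps_j$ H-converges to $\eps$, $E_j\rightharpoonup E$ in $L^2$, $\curl E_j$ is bounded in $L^2$ and $\operatorname{div}\eps_jE_j=0$, then $\eps_jE_j\rightharpoonup\eps E$ in $L^2$ and $\eps_jE_j\cdot\bar E_j\to\eps E\cdot\bar E$ as distributions.
\end{enumerate}

\begin{lemma}\label{lem:adm}
There is $c_*\in(0,1/4]$, depending on $\eps_*$, such that every real symmetric matrix $M$ with
\begin{equation}\label{eq:adm}
\|M-(1+\alpha)I\|\le c_*\alpha\quad\text{for some }\alpha\in(0,c_*]
\end{equation}
is of the form described in {\rm(H1)}.
\end{lemma}
\begin{proof}
Let $\beta=(\eps_*-1)^{-1}$ and $\theta=(1+3\beta)/(1+\tr(M-I)^{-1})$. For small $c_*$ we have $0<\theta<1$ and $\theta(M-I)^{-1}=(\frac13+\beta)(I+\BO(c_*))$. The matrix $N=(\theta(M-I)^{-1}-\beta I)/(1-\theta)$ is therefore positive, and its trace is one by the choice of $\theta$.
\end{proof}

We call the matrices satisfying \eqref{eq:adm} \emph{admissible}.

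\begin{proposition}\label{prop:hom}
Let an object lying in $B_a$ be coated with a permittivity $\eps_c$ that is admissible on $\Omega=\{2a<r<b\}$ and equal to $I$ elsewhere. Assume that the result is an object, with scattering operator $T_c$. Then there are finite unions of cubes $D_j\subset\Omega$ such that the coatings $\eps_j=1+(\eps_*-1)\mathbf 1_{D_j}$ give objects for large $j$, and their scattering operators satisfy $\|T_j-T_c\|_*\to0$.
\end{proposition}
\begin{proof}
Choose $D_j$ by (H2). Let $E_j$ be total fields for $\eps_j$ with incident parts $\U f_j$. Suppose that $\|E_j\|_{L^2(\Omega)}$ is bounded and that $\Lambda^{-1}f_j\rightharpoonup\Lambda^{-1}f$ in $\ell^2$. Regarding $(\eps_j-1)E_j$ as a current for the uncoated object, we see that $E_j$ is bounded in $H_{\rm loc}(\curl)$. By (H3) on $\{a<r<b+1\}$, every weak limit is the total field $E$ for $\eps_c$ with incident part $\U f$. If $f=0$, then $E=0$, and the second part of (H3) gives $\|E_j\|_{L^2(\Omega)}\to0$. Arguing by contradiction, we conclude that $\|E_j\|_{L^2(\Omega)}\le C\|\Lambda^{-1}f_j\|$ for large $j$ and all total fields. In particular, uniqueness holds.

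By Lemma~\ref{lem:box}, $T_jf_j=\U\tp((\eps_j-1)E_j+J_{o,j})$, and the currents converge weakly to those associated with $E$. Since $\Lambda\U\tp$ is compact, $\Lambda T_jf_j\to\Lambda T_cf$ strongly whenever $\Lambda^{-1}f_j\rightharpoonup\Lambda^{-1}f$. As $\Lambda T_c\Lambda$ is compact, this is convergence in norm.
\end{proof}

\section{An invisible resonator}\label{sec:resonator}
We fix $a\ge1$ and a small $\kappa\in(0,1/4)$, to be chosen in Lemma~\ref{lem:TM}. Let $L$ be a large odd integer, and put
\[
\nu=L+\tfrac12,\qquad z=\frac{r^2}{\nu^2},\qquad R=\nu\sqrt{1-2\kappa^2},\qquad R_1=\nu\sqrt{1-\tfrac32\kappa^2},\qquad b=\nu\sqrt{1-\kappa^2}.
\]
All statements below are for $\nu$ large enough. The positive constants $C$ and $c$ may change from line to line and may depend on $a$ and $\kappa$, but not on $\nu$ or on the channel. Constants denoted by $C_0$ are absolute. Primes are derivatives in $r$.

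\subsection{The Darboux transformation}
Let $z_1=1-\kappa^2/2$, and define $K$ and $K_0$ on $(0,z_1]$ by
\begin{equation}\label{eq:K}
2z\,\partial_zK=\nu(K^2-1+z),\qquad z\,\partial_zK_0=\nu K_0(K_0-K),\qquad K(z_1)=K_0(z_1)=\kappa/\sqrt2.
\end{equation}
The signs of the right-hand sides show that both functions remain in $[\kappa/\sqrt2,1]$ as $z$ decreases.

\begin{lemma}\label{lem:K}
For every $z_2<z_1$, the functions $K$ and $K_0$ are equal to $\sqrt{1-z}+\BO(1/\nu)$ on $(0,z_2]$, together with each of their $z$-derivatives.
\end{lemma}
\begin{proof}
The function $Y=1/K_0$ solves $z\,\partial_zY=\nu(KY-1)$. For $j\ge1$, let $y$ be $\partial_z^jK$ or $\partial_z^jY$. Then
\[
z\,\partial_zy=\nu\big((K-j/\nu)y+h\big),
\]
where $h$ is a fixed polynomial in lower derivatives and, in the second case, in derivatives of $K$. Hence
\[
|y(z)|\le|y(z')|(z/z')^{\kappa\nu/2}+\frac2\kappa\sup_{(0,z']}|h|\qquad(z\le z').
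\]
For fixed $z'$, the equations show that $y(z')$ grows at most polynomially in $\nu$. By induction on $j$, shrinking the interval slightly at each step, all derivatives of $K$, and then of $Y$, are bounded on $(0,z_2]$. The equations now give $K^2-1+z=\BO(1/\nu)$ and $KY-1=\BO(1/\nu)$, with all derivatives.
\end{proof}

From now on $a\le r\le b+1$. We define $s\in(0,1)$ by $z\,\partial_zs=-\nu K_0s(1-s)$, with $s=1/2$ at $r=R$, and we set
\[
k=\nu K,\qquad g=2\nu K_0s,\qquad\alpha=-\frac{2g'}r,\qquad\eps_t=1+\alpha,\qquad\omega=\sqrt{s(1-s)}.
\]
The function $\omega$ increases for $r<R$ and decreases for $r>R$. From \eqref{eq:K},
\begin{equation}\label{eq:ric}
rk'=k^2+r^2-\nu^2,\qquad rg'=g(g-2k).
\end{equation}

\begin{lemma}\label{lem:darboux}
Let $\lambda\ne\lambda_L$. If $u$ solves $u''=(\lambda/r^2-1)u$, then
\[
\mathcal Du=u+\frac{g}{\lambda-\lambda_L}\Big(ru'+\big(k-\tfrac12\big)u\Big)
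\]
solves \eqref{eq:TE}, and $\mathcal D$ preserves Wronskians. For $\lambda=\lambda_L$, equation \eqref{eq:TE} has the positive solution $\varphi^{\rm TE}=\sqrt{2\nu rK_0}\,\omega$.
\end{lemma}
\begin{proof}
Denote $r\partial_r$ by a dot, and put $\Delta=\lambda-\lambda_L$ and $u=\sqrt r\,y$. Since $\lambda_L=\nu^2-1/4$, we have $\ddot y=(\Delta+\nu^2-r^2)y$. Let $N=(\dot y+ky)/\Delta$ and $\tilde y=y+gN$, so that $\mathcal Du=\sqrt r\,\tilde y$. Using \eqref{eq:ric}, we find successively
\begin{equation}\label{eq:calc}
\dot N=y+kN,\qquad\dot{\tilde y}=\Delta N+(g-k)\tilde y,\qquad\ddot{\tilde y}=(\Delta+\nu^2-r^2+2\dot g)\tilde y.
\end{equation}
As $2\dot g=-r^2\alpha$, the last identity is \eqref{eq:TE}. For two solutions, both Wronskians are equal to $\Delta(y_1N_2-y_2N_1)$. Finally, $\tilde y=r^{-1/2}\varphi^{\rm TE}=\sqrt{g(1-s)}$ satisfies $\dot{\tilde y}=(g-k)\tilde y$, which implies the last identity in \eqref{eq:calc} with $\Delta=0$.
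\end{proof}

The solution for $\lambda=0$ will be needed for the TM polarisation. We write
\[
w=\mathcal De^{ir}=e^{ir}\Big(1-\frac{g(k-\frac12+ir)}{\lambda_L}\Big),\qquad\sigma=\tfrac12(|w|^2)'.
\]
It satisfies $w''=-\eps_tw$ and $\Im(\bar ww')=1$.

\begin{lemma}\label{lem:alpha}
We have $0<\alpha\le16\kappa^2$. Moreover, $\alpha=\BO(1/\nu)$ for $r\le\nu/2$, $\alpha\ge c$ on $[R,R+1]$, and $s$, $g$ and $\alpha$ are $\BO(e^{-c\nu})$ for $r\ge R_1$. Finally,
\[
\tfrac12\le|w|^2\le2,\qquad|\sigma|+|\sigma'|\le C_0\kappa\alpha.
\]
\end{lemma}
\begin{proof}
Let $\Theta=K_0^2s(1-s)/z$. Then $\alpha=8\Theta-8\nu^{-1}s\,\partial_zK_0$. By Lemma~\ref{lem:K}, $1/3\le-\partial_zK_0\le C$, and so
\begin{equation}\label{eq:alpha}
\Theta+s/\nu\le\alpha\le8\Theta+Cs/\nu.
\end{equation}
Furthermore,
\[
\log\frac s{1-s}=-\nu\int_{1-2\kappa^2}^zK_0\,\frac{dz}z.
\]
Thus $z^{-2}(1-s)=\BO(e^{-c\nu})$ for $z\le1-3\kappa^2$, and $s=\BO(e^{-c\nu})$ for $r\ge R_1$, while $c\le s\le1/2$ on $[R,R+1]$. For $z\ge1-3\kappa^2$ we have $K_0\le2\kappa$ and $z\ge13/16$. The assertions on $s$, $g$ and $\alpha$ follow.

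By Lemma~\ref{lem:K},
\[
|w|^2=1-\frac{g(2k-1)}{\lambda_L}+\frac{g^2((k-\frac12)^2+r^2)}{\lambda_L^2}=1-4K_0^2s(1-s)+\frac s\nu(b_1+b_2s),
\]
where $b_1$ and $b_2$ are functions of $z$ that are bounded together with each of their derivatives. This gives the bounds on $|w|$. We differentiate once and twice, using $\partial_r=2\nu^{-1}\sqrt z\,\partial_z$ and $s'=-2K_0z^{-1/2}s(1-s)$. For $z\ge1-3\kappa^2$, the terms in which all derivatives fall on $s$ in $4K_0^2s(1-s)$ are bounded by $C_0\kappa\Theta$, and the other terms are $\BO(\nu^{-1})(\Theta+s/\nu)$. For $z\le1-3\kappa^2$, we have $s\ge1/2$ and all terms are $\BO(\nu^{-2})$. We conclude by \eqref{eq:alpha}.
\end{proof}

\subsection{The TM polarisation}
We now choose $\eps_r$ so that \eqref{eq:TM} is a Liouville transform of \eqref{eq:TE}. Let $\vartheta$ be a continuous argument of $w$, so that $\vartheta'=|w|^{-2}$. For $2a\le r\le b$, we define $\rho$, $p$ and $\eps_r$ by
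\begin{equation}\label{eq:rho}
\vartheta(\rho)=\vartheta(r)-\arctan\sigma(r),\qquad p=\frac{\sqrt{1+\sigma(r)^2}}{|w(r)||w(\rho)|},\qquad\eps_r=\frac{\eps_t\,\rho^2}{r^2(\rho')^2}.
\end{equation}

\begin{lemma}\label{lem:TM}
If $\kappa$ is small enough, depending only on $\eps_*$, then
\[
|\rho-r|+|\rho'-1|+|\eps_r-\eps_t|\le C_0\kappa\alpha\le c_*\alpha/2,\qquad\alpha\le c_*.
\]
If $y$ solves \eqref{eq:TE}, then $v=p\cdot(y\circ\rho)$ solves \eqref{eq:TM} with the same $\lambda$, and
\begin{equation}\label{eq:liou}
[v](r)=\begin{pmatrix}p&0\\p'/\eps_t&1/p\end{pmatrix}[y](\rho(r)),\qquad|p-1|+|p'|\le C\big(\alpha(r)+\alpha(\rho)\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $|\rho-r|\le2|\sigma(r)|\le1$ for small $\kappa$, so $\rho$ is well defined. Moreover,
\[
\rho'=|w(\rho)|^2\Big(|w(r)|^{-2}-\frac{\sigma'}{1+\sigma^2}\Big),\qquad\big||w(\rho)|^2-|w(r)|^2\big|\le2\sup|\sigma|\,|\rho-r|.
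\]
The first line of the statement follows from Lemma~\ref{lem:alpha}.

The definitions \eqref{eq:rho} say that $v_0:=-iw'$ is equal to $p\cdot(w\circ\rho)$. Since $v_0'/\eps_t=iw$, the function $v_0$ solves \eqref{eq:TM} with $\lambda=0$, and $\Im(\bar v_0v_0')=\eps_t$. Hence $p^2\rho'=\eps_t$. This identity and \eqref{eq:rho} give \eqref{eq:liou}. Differentiating once more,
\[
(v^{[1]})'=\Big(\Big(\frac{p'}{\eps_t}\Big)'-\frac{\rho'\eps_t(\rho)}p\Big)y(\rho)+\frac{\lambda\rho'}{p\rho^2}\,y(\rho).
\]
The case $y=w$, $\lambda=0$ shows that the coefficient in the large parentheses is $-p$. As $\rho'/(p^2\rho^2)=1/(\eps_rr^2)$, this is \eqref{eq:TM}.
\end{proof}

We fix such a $\kappa$.

\begin{definition}
The \emph{resonator} $\eps_\nu$ is the radial permittivity given by $(\eps_r,\eps_t)$ on $\Omega=\{2a<r<b\}$ and by $I$ elsewhere.
\end{definition}

By Lemma~\ref{lem:TM}, $\eps_\nu$ is admissible on $\Omega$. It remains so after any sufficiently small real symmetric perturbation supported in the layer
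\[
\Sigma=\{R<r<R+1\},
\]
and the permitted size of the perturbation does not depend on $\nu$.

\subsection{The resolvent of the resonator}
Let $G$ be the outgoing resolvent of $\eps_\nu$, and let $u$ and $v$ be as in \eqref{eq:green}. The solution $\hat u=u/W(v,u)$ is equal to $\psi_l+t_n\xi_l$ for $r\ge b$, which defines $t_n$. We set
\[
\U^\flat f=\sum_{l<L}f_nE_n[\hat u],\qquad T^\flat=\diag(t_n\mathbf 1_{l<L}).
\]
In the $2(2L+1)$ channels of degree $L$, let $\varphi$ be $\varphi^{\rm TE}$ or $p\cdot(\varphi^{\rm TE}\circ\rho)$, according to the polarisation. We denote by $\Phi\colon\mathbb C^{2(2L+1)}\to L^2(\Sigma)$ the operator whose columns are the real fields $E_n[\varphi]|_\Sigma$. These are the whispering-gallery modes. The next result shows that, apart from them, the resonator is almost invisible from outside and from inside.

\begin{proposition}\label{prop:res}
On $L^2(B_b)$ we have $G=G^\flat+\tilde\Phi\,\mathsf d^{-1}\tilde\Phi\tp$, where $G^\flat=G$ in the channels with $l\ne L$, and the following hold.
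\begin{enumerate}
\item[(i)] $\|G^\flat\|+\|\tilde\Phi\|+\|\U^\flat\|\le\nu^C$. For each fixed channel, $|[v]|\le\nu^C$ on $[R,R+1]$.
\item[(ii)] The matrix $\mathsf d$ is diagonal and invertible. The norms of $\mathsf d$, $\tilde\Phi|_{B_a}$ and $\tilde\Phi|_\Sigma-\Phi$ are $\BO(e^{-c\nu})$.
\item[(iii)] As $\nu\to\infty$,
\[
\|G^\flat-G_0\|_{L^2(B_a)\to L^2(B_a)}+\|(\U^\flat+\U)\Lambda\|_{\ell^2\to L^2(B_a)}+\|T^\flat\|_*\to0.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We work in one channel at a time and drop the index $l$ from $\psi$, $\xi$ and $M$.

\emph{Step 1: a criterion.} Let $l\le3\nu$ and $R\le r_*\le b$. Consider an operator of the form \eqref{eq:green} on $B_{r_*}$ with kernel $y_1(r_<)y_2(r_>)$. Assume that $W(y_2,y_1)=1$, that $y_1$ is a multiple of $\psi$ on $(0,2a]$, and that
\begin{equation}\label{eq:crit}
|[y_1](r)|\,|[y_2](r')|\le\nu^C\qquad(2a\le r\le r'\le r_*).
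\end{equation}
On $(0,2a]$ we have $y_1=c_1\psi$ and $y_2=\xi/c_1+c_2\psi$, with $c_j=W(\xi,y_j)(2a)$. So on $B_{2a}$ the operator is
\[
G_0+\beta\,E_n[\psi]\otimes E_n[\psi],\qquad\beta=c_1c_2,\qquad|\beta|\le\nu^CM(2a)^2.
\]
By Lemma~\ref{lem:bessel} and \eqref{eq:crit}, its norm on $L^2(B_{r_*})$ is at most $\nu^C$. If $l>\nu^{1/10}$, it differs from $G_0$ on $B_a$ by at most $\nu^CM(2a)^2/M(a)^2\le\nu^Ce^{-cl}$, which tends to zero.

\emph{Step 2: $l\le3\nu$ and $l\ne L$.} For a vacuum solution $y$, let $\tilde y$ be $\mathcal Dy$ or $p\cdot(\mathcal Dy\circ\rho)$, according to the polarisation. This map preserves Wronskians. By Lemmas~\ref{lem:alpha} and \ref{lem:TM}, $\nu|\rho-r|/r=\BO(1)$, so $M(\rho)$ and $M(r)$ are comparable. From \eqref{eq:calc} and \eqref{eq:liou} we obtain
\[
|[\tilde\psi]|\le\nu^C/M,\qquad|[\tilde\xi]|\le\nu^CM\qquad\text{on }[2a,b].
\]
Since $g$ and $\alpha$ are exponentially small near $b$,
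\begin{equation}\label{eq:atb}
[\tilde y](b)=\big(I+\BO(e^{-c\nu})\big)[y](b).
\end{equation}
Near $2a$, we have $g=2\nu+\BO(1)$ and $k=\nu+\BO(1)$, while $g'$, $k'$ and $\alpha$ are $\BO(1/\nu)$. Therefore
\begin{equation}\label{eq:ata}
[\tilde y](2a)=\big(-I+\BO(l^2/\nu)\big)[y](2a)\qquad\text{if }l\le\nu^{1/10}.
\end{equation}

On $[2a,b]$, write $u=A\tilde\psi+B\tilde\xi$ and $v=A'\tilde\xi+B'\tilde\psi$. Evaluating Wronskians at $2a$ and at $b$, and using \eqref{eq:atb}, we get
\[
|A|\le\nu^C,\qquad|B|\le\nu^CM(2a)^{-2},\qquad A'=1+\BO(e^{-c\nu}),\qquad B'=\BO(e^{-c\nu})M(b)^2.
\]
Consequently,
\[
W(v,u)=AA'-BB'=A+\BO(e^{-c\nu}),\qquad t_n=W(\hat u,\psi)(b)=\frac{B+\BO(e^{-c\nu})}{W(v,u)}.
\]
If $l\le\nu^{1/10}$, then \eqref{eq:ata} gives
\[
A=-1+\BO(l^4/\nu),\qquad B=\BO(l^4/\nu),\qquad W(\xi,v)(2a)=\BO(l^4/\nu)M(2a)^2.
\]
If $l>\nu^{1/10}$, we apply Lemma~\ref{lem:match} on $[2a,4a]$ to $y=u$, with $y_+=\tilde\psi$, $y_-=\tilde\xi$ and the weight $1/M$. Here $\psi\psi'\ge0$ at $2a$, and $|[\psi]|\ge1/|[\xi]|$. We obtain $|A|\ge\nu^{-C}$.

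In both cases, $|[\hat u]|\le\nu^C/M$ and $|[v]|\le\nu^CM$ on $[2a,b]$, so Step 1 applies to $y_1=\hat u$, $y_2=v$. This proves (i) in these channels. For $l\le\nu^{1/10}$, we have on $B_a$
\[
\hat u=(-1+\BO(l^4/\nu))\psi,\qquad|\beta|\,\|E_n[\psi]\|_{L^2(B_a)}^2=\BO(l^6/\nu),
\]
and $(1+l)^4t_n=\BO(l^8/\nu)$. This gives (iii) for these $l$. For larger $l$, (iii) follows from Step 1 and from the exponential growth of $M(a)$ and $M(2a)$ in $l$.

\emph{Step 3: $l>3\nu$.} Here $\lambda/r^2\ge9$ in $B_b$, the eigenvalues of $\eps_\nu$ lie in $[1,2]$, and $\Re(\xi'/\xi)\le0$. Let $E=GJ$. In a TE channel, integration by parts gives
\[
\int_{B_b}\Big(\frac\lambda{r^2}-\eps_t\Big)|E|^2\le\|J\|\|E\|.
\]
In a TM channel, the field $H=\curl E$ satisfies $\|\curl H\|^2\ge9\|H\|^2$ in $L^2(B_b)$ and
\[
\int_{B_b}\big(\eps_\nu^{-1}\curl H\cdot\curl\bar H-|H|^2\big)\le\|J\|\|\curl H\|,
\]
and $E=\eps_\nu^{-1}(\curl H-J)$. In both cases $\|G\|\le C$. Next,
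\[
G-G_0=G_0(\eps_\nu-I)G_0+G_0(\eps_\nu-I)G(\eps_\nu-I)G_0.
\]
By \eqref{eq:green} and Lemma~\ref{lem:bessel}, the blocks of $G_0$ between $B_a$ and $\Omega$ have norm at most $l^CM(2a)/M(a)\le l^Ce^{-cl}$. This gives (iii).

\emph{Step 4: $l=L$.} Since $|(\log\omega)'|\le\nu/r$, the values $\omega(\rho)$ and $\omega(r)$ are comparable. So $\varphi\ge\nu^{-C}\omega$ and $|[\varphi]|\le\nu^C\omega$ on $[2a,b]$. Let
\[
\varphi_*(r)=\varphi(r)\int_R^r\frac{\hat\eps}{\varphi^2}.
\]
This is a solution with $W(\varphi,\varphi_*)=1$. As $\omega$ is monotone on each side of $R$, we have $|[\varphi_*]|\le\nu^C/\omega$.

We apply Lemma~\ref{lem:match} with $y_+=\varphi$, $y_-=\varphi_*$ and the weight $\omega$, first to $u$ on $[2a,4a]$ with $r_0=2a$, and then to $v$ on $[R_1,b]$ with $r_0=b$. On both intervals $q>0$ and $\omega$ grows by a factor $e^{c\nu}$. The sign condition at $b$ is $MM'\le0$. After multiplying $u$ and $v$ by constants, we obtain
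\[
u=\varphi+d_-\varphi_*,\qquad v=\varphi+d_+\varphi_*,\qquad|d_-|\le\nu^C\omega(2a)^2,\qquad|d_+|\le\nu^C\omega(b)^2.
\]
Hence $|[u]|\le\nu^C\omega$ on $[2a,R]$ and $|[v]|\le\nu^C\omega$ on $[R,b]$. The number $d_n=W(v,u)=d_--d_+$ is non-zero and $\BO(e^{-c\nu})$.

We let $\mathsf d=\diag(d_n)$, and we let the $n$-th column of $\tilde\Phi$ be $E_n[u]$ for $r<R$ and $E_n[v]$ for $r>R$. The columns have polynomially bounded norm, and (ii) holds because $\omega(2a)$ and $\omega(b)$ are exponentially small. Since $u-v=d_n\varphi_*$, the kernel of $G-\tilde\Phi\,\mathsf d^{-1}\tilde\Phi\tp$ is
\[
\begin{cases}-u(r_<)\varphi_*(r_>)&\text{if }r_><R,\\\varphi_*(r_<)v(r_>)&\text{if }r_<>R,\\0&\text{otherwise}.\end{cases}
\]
The first part satisfies the hypotheses of Step 1 with $r_*=R$. The second part is bounded by $\nu^C\omega(r_>)/\omega(r_<)\le\nu^C$, and so are the corresponding products of Cauchy data. This completes the proof.
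\end{proof}

\section{Resonant rank reduction}\label{sec:rank}
In this section, we fix a channel $n$ and denote by $e\in\ell^2$ the corresponding basis vector. Constants may now depend on this channel and on the enclosed object. We first construct a current in $\Sigma$ that detects only the outgoing wave in channel $n$.

\begin{lemma}\label{lem:F}
There are a real field $F$ supported in $\Sigma$ and a real number $\gamma$, with $\|F\|_\infty+|\gamma|\le\nu^C$, such that $\Phi\tp F=0$,
\[
(\U^\flat)\tp F=T^\flat e,\qquad F\tp G^\flat F=\gamma+e\tp T^\flat e,
\]
and
\[
G^\flat F=\U^\flat e\quad\text{on }B_a,\qquad F\tp G^\flat J=e\tp(\U^\flat)\tp J\quad\text{for }J\in L^2(B_a).
\]
\end{lemma}
\begin{proof}
The real solutions $\Re v$ and $\Im v$ have Wronskian one, and their Cauchy data on $[R,R+1]$ are bounded by $\nu^C$. The coefficients of the equation are bounded on this interval, so $\|E_n[y]\|_{L^2(\Sigma)}\ge\nu^{-C}|[y](R)|$ for every solution $y$. The Gram matrix of $E_n[\Re v]$ and $E_n[\Im v]$ in $L^2(\Sigma)$ therefore has an inverse of norm at most $\nu^C$. We take for $F$ the real linear combination of these two fields, restricted to $\Sigma$, for which
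\[
\int F\cdot E_n[\Re v]=1,\qquad\int F\cdot E_n[\Im v]=0.
\]
It is orthogonal to the channels of degree $L$. We have $\hat u=\Im v+t_nv$, since this holds for $r\ge b$. Thus $\int F\cdot E_n[v]=1$ and $\int F\cdot E_n[\hat u]=t_n$, and the identities follow from \eqref{eq:green}. The number $\gamma$ is the contribution of the kernel $(\Im v)(r_<)v(r_>)$ and of the local term. Its imaginary part is $(\int F\cdot E_n[\Im v])^2=0$.
\end{proof}

We write $\Phi=(\Phi_0,\Phi')$, where $\Phi_0$ is the TE mode with $m=0$. The next lemma provides a perturbation that detunes all the other modes, and one that makes $\Phi_0$ radiate like $F$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item[(i)] Let $Q_1=\mathbf 1_\Sigma(\hat x\otimes\hat x+\mathbf e_3\otimes\mathbf e_3)$, where $\mathbf e_3$ is the polar axis. Then $Q_1\Phi_0=0$ and $\mathcal C:=(\Phi')\tp Q_1\Phi'\ge\nu^{-C}$.
\item[(ii)] For $0<h<1$, there is a real symmetric matrix function $Q_2$ supported in $\Sigma$ such that $\|Q_2\|_\infty\le\nu^Ch^{-8}$ and $\|Q_2\Phi_0-F\|_{L^2}\le\nu^Ch^2$.
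\end{enumerate}
\end{lemma}
\begin{proof}
(i) The field $\Phi_0$ is azimuthal, so $Q_1\Phi_0=0$. Recall that $\varphi\ge\nu^{-C}$ on $[R,R+1]$. Let $E=\Phi'\zeta=E^{\rm TE}+E^{\rm TM}$. By \eqref{eq:TM}, $\|\hat x\cdot E\|\ge\nu^{-C}|\zeta^{\rm TM}|$. Moreover, $\sqrt\lambda\,\mathbf e_3\cdot\mathbf V_{lm}$ is the azimuthal derivative of $Y_{lm}$. These derivatives are orthogonal and have norm $|m|\ge1$. Hence
\[
\nu^{-C}|\zeta^{\rm TE}|\le\|\mathbf e_3\cdot E^{\rm TE}\|\le\|\mathbf e_3\cdot E\|+\nu^C|\zeta^{\rm TM}|.
\]
Since $\zeta^*\mathcal C\zeta=\|\hat x\cdot E\|^2+\|\mathbf e_3\cdot E\|^2$, the claim follows.

(ii) Let $t=\hat x\cdot\mathbf e_3$, and let $y=\partial_tP_L$ be the derivative of the Legendre polynomial. Then $|\Phi_0|\ge\nu^{-C}\sqrt{1-t^2}\,|y(t)|$ on $\Sigma$. Sonin's function \cite[\S7.3]{Sze}
\[
S=y^2+\frac{(1-t^2)(\partial_ty)^2}{\lambda_L-2}\qquad\text{satisfies}\qquad\partial_tS=\frac{6t(\partial_ty)^2}{\lambda_L-2}.
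\]
As $L$ is odd, $S(0)\ge L^2P_{L-1}(0)^2\ge1$. Thus $y^2+(\partial_ty)^2\ge1$ on $[-1,1]$.

Let $\Sigma'\subset\Sigma$ be the set where $t$ is at distance at least $h^4$ from $\pm1$ and from the zeros of $y$, all of which are real. On $\Sigma'$ we have $|\partial_ty|\le Lh^{-4}|y|$, and hence $|\Phi_0|\ge\nu^{-C}h^8$. Also, $|\Sigma\setminus\Sigma'|\le\nu^Ch^4$. The matrix function
\[
Q_2=\mathbf 1_{\Sigma'}\Big(\frac{F\otimes\Phi_0+\Phi_0\otimes F}{|\Phi_0|^2}-\frac{F\cdot\Phi_0}{|\Phi_0|^4}\,\Phi_0\otimes\Phi_0\Big)
\]
satisfies $Q_2\Phi_0=\mathbf 1_{\Sigma'}F$, and both estimates follow.
\end{proof}

For $\tau\in\R$ with $\tau+e\tp Te\ne0$, we define
\[
\mathcal R_{e,\tau}(T)=T-\frac{(Te)(e\tp T)}{\tau+e\tp Te}.
\]

\begin{theorem}\label{thm:step}
Let $T$ be the scattering operator of an object lying in $B_a$, $a\ge1$, and assume that $\tau+e\tp Te\ne0$. Then $\mathcal R_{e,\tau}(T)$ is a limit, in the norm $\|\cdot\|_*$, of scattering operators of objects obtained by adding the dielectric $\eps_*$ on finite unions of cubes outside $B_{2a}$.
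\end{theorem}
\begin{proof}
Let $h=\nu^{-N_0}$, where $N_0$ is a large fixed integer. The exponents $C$ below do not depend on $N_0$, and we choose $N_0$ so large that all terms $\nu^Ch$ tend to zero. We coat the object with $\eps_\nu+Q$, where
\[
Q=h^2Q_1+h^{12}(Q_2+c_\nu\mathbf 1_\Sigma I)
\]
and the real number $c_\nu$ is determined by
\begin{equation}\label{eq:tune}
\Phi_0\tp Q\Phi_0=h^{24}(\tau-\gamma).
\end{equation}
Since $\Phi_0\tp F=0$, Lemma~\ref{lem:Q} gives $c_\nu=\BO(\nu^Ch^2)$. Hence
\begin{equation}\label{eq:Q}
Q=h^2Q_1+\BO(\nu^Ch^4),\qquad h^{-12}Q\Phi_0=F+\BO(\nu^Ch^2).
\end{equation}
In particular, $\eps_\nu+Q$ is admissible on $\Omega$. By Proposition~\ref{prop:hom}, it suffices to show that this coating gives an object for large $\nu$, and that its scattering operator $T_\nu$ converges to $\mathcal R_{e,\tau}(T)$.

\emph{Step 1: reduction to the layer.} We measure incident coefficients by $\|\Lambda^{-1}f\|$, outgoing coefficients by $\|\Lambda f\|$, and fields in $L^2$. The symbol $\mathcal E(\cdot)$ stands for a linear map of norm $\BO(e^{-c\nu})$. Let $\Pi$ be the projection onto the channels with $l\ge L$. Applying the last part of Lemma~\ref{lem:bessel} on $[b,l\sqrt{1-\kappa^2/2}]$, we see that $M_l(b)\ge e^{cl}$ in these channels. So $\U\Pi f=\mathcal E(f)$ on $B_b$.

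Let $E$ be any total field with incident part $\U f$, modified as in Lemma~\ref{lem:box}, and let $J=J_o+QE$. Then
\[
E=\U^\flat f+\U\Pi f+G\big(J+(\eps_\nu-I)\U\Pi f\big).
\]
We introduce the modal amplitudes $\zeta=\mathsf d^{-1}\tilde\Phi\tp(J+(\eps_\nu-I)\U\Pi f)$. By Proposition~\ref{prop:res},
\[
E=\U^\flat f+G^\flat J+\tilde\Phi\zeta+\mathcal E(f)\quad\text{on }B_b,\qquad\tilde\Phi\tp J=\mathcal E(f,\zeta).
\]
The outgoing coefficients of $E$, which we denote by $T_\nu f$, are given by \eqref{eq:green} for $l<L$ and by $\U\tp((\eps_\nu-I)E+J)$ for $l\ge L$. Thus
\[
T_\nu f=T^\flat f+(\U^\flat)\tp J+\mathcal E(f,J,\zeta).
\]

By Proposition~\ref{prop:res}(iii), the operator $Z_\nu=(I-Z(G^\flat-G_0))^{-1}Z$ on $L^2(B_a)$ is well defined and converges to $Z$. Lemma~\ref{lem:box} gives
\[
J_o=Z_\nu(\U^\flat f+G^\flat QE)+\mathcal E(f,\zeta).
\]
We set
\begin{align*}
G^o&=G^\flat+G^\flat Z_\nu G^\flat,&\U^o&=\U^\flat+G^\flat Z_\nu\U^\flat,\\
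T^o&=T^\flat+(\U^\flat)\tp Z_\nu\U^\flat,&\mathcal V^o&=(\U^\flat)\tp+(\U^\flat)\tp Z_\nu G^\flat.
\end{align*}
These operators have norm at most $\nu^C$, and $T^o\to\U\tp Z\U=T$ in $\|\cdot\|_*$. From now on $E$ denotes the restriction of the field to $\Sigma$. Eliminating $J_o$, we obtain
\begin{align}
E&=\U^of+G^oQE+\Phi\zeta+\mathcal E(f,\zeta),\label{eq:s1}\\
\Phi\tp QE&=\mathcal E(f,\zeta,E),\label{eq:s2}\\
T_\nu f&=T^of+\mathcal V^oQE+\mathcal E(f,\zeta,E).\label{eq:s3}
\end{align}
Furthermore, Lemma~\ref{lem:F} yields
\begin{equation}\label{eq:Fo}
\mathcal V^oF=T^oe,\qquad F\tp\U^o=e\tp T^o,\qquad F\tp G^oF=\gamma+e\tp T^oe.
\end{equation}

\emph{Step 2: the finite-dimensional system.} We rescale the modes by setting $\Psi=(h^{-12}\Phi_0,h^{-1}\Phi')$ and $\Phi\zeta=\Psi\hat\zeta$, with $\hat\zeta=(\hat\zeta_0,\hat\zeta')$. Since $h$ is a fixed power of $\nu$, exponentially small terms remain exponentially small. By \eqref{eq:tune}, \eqref{eq:Q} and $\Phi\tp F=0$,
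\[
Q\Psi=(F,0)+\BO(\nu^Ch),\qquad\Psi\tp Q\Psi=\diag(\tau-\gamma,\mathcal C)+\BO(\nu^Ch).
\]
As $\|Q\|\|G^o\|=\BO(\nu^Ch^2)$, we can solve \eqref{eq:s1} for $E$ and obtain
\[
QE=\hat Q(\U^of+\Psi\hat\zeta)+\mathcal E(f,\hat\zeta),\qquad\hat Q=Q+QG^o(I-QG^o)^{-1}Q.
\]
Using \eqref{eq:Fo}, we find
\begin{gather*}
\hat Q\Psi=(F,0)+\BO(\nu^Ch),\qquad\Psi\tp\hat Q\,\U^o=\begin{pmatrix}e\tp T^o\\0\end{pmatrix}+\BO(\nu^Ch),\\
\Psi\tp\hat Q\Psi=\diag(\tau+e\tp T^oe,\ \mathcal C)+\BO(\nu^Ch).
\end{gather*}
The last matrix has an inverse of norm at most $\nu^C$, because $\tau+e\tp T^oe\to\tau+e\tp Te\neq0$ and $\mathcal C\ge\nu^{-C}$. Equation \eqref{eq:s2} therefore gives
\[
\hat\zeta_0=-\frac{e\tp T^of}{\tau+e\tp T^oe}+\BO(\nu^Ch)f,\qquad\hat\zeta'=\BO(\nu^Ch)f,\qquad QE=\hat\zeta_0F+\BO(\nu^Ch)f.
\]

If $f=0$, then $\zeta$, $QE$ and $J_o$ vanish, and hence so does the modified field. The original field then vanishes outside $B_a$ and is an outgoing solution for the uncoated object, so it is zero. Thus the coating gives an object. For general $f$, \eqref{eq:s3} and \eqref{eq:Fo} show that
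\[
\|T_\nu-\mathcal R_{e,\tau}(T^o)\|_*=\BO(\nu^Ch),
\]
and we conclude since $T^o\to T$.
\end{proof}

\section{Construction of the cloak}\label{sec:cloak}
It remains to show that finitely many rank reductions make the scattering operator small. This is where the passivity of the object is used. Let $\Pi_N$ be the projection onto the channels with $l\le N$. Below, inverses are taken on its range.

\begin{lemma}\label{lem:schur}
Let $T$ be the scattering operator of an object. For each $N$ there is a set of positive measure of real numbers $\tau$ for which
\[
T_{N,\tau}=T-T\Pi_N(\tau+\Pi_NT\Pi_N)^{-1}\Pi_NT
\]
is well defined and satisfies $\|T_{N,\tau}\|_*\le C/N$, where $C$ depends only on $T$.
\end{lemma}
\begin{proof}
The matrix $X=\Pi_NT\Pi_N$ has size $n_N=2N(N+2)$, and $\Im X\ge0$. Let $\tau_0=N^{-9}$ and $d=\tau_0/(4n_N)$. The numbers $\tau\in[\tau_0,2\tau_0]$ at distance at least $d$ from the spectrum of $-X$ form a set of measure at least $\tau_0/2$.

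For such a $\tau$, we bound $Y=(\tau+X)^{-1}$ by a triangularisation argument, as in \cite{DS}. We have $\Im Y=-Y^*(\Im X)Y\le0$. In an orthonormal basis in which $Y$ is upper triangular, the diagonal entries have modulus at most $1/d$. For $j<k$,
\[
|Y_{jk}|=2|(\Im Y)_{jk}|\le2|Y_{jj}Y_{kk}|^{1/2}\le2/d.
\]
Hence $\|Y\|\le8n_N^2/\tau_0$.

By Lemma~\ref{lem:box}, $\Lambda^jT\Lambda^j$ is bounded for all $j$, so $\|T-X\|_*$ decays faster than any power of $N$. Since $\|\Lambda\Pi_N\|=(1+N)^2$ and $\|Y\|$ grow polynomially, $T_{N,\tau}$ differs from $X-XYX=\tau\Pi_N-\tau^2Y$ by $\BO(1/N)$ in the norm $\|\cdot\|_*$. Finally,
\[
\|\tau\Pi_N-\tau^2Y\|_*\le(1+N)^4(2+32n_N^2)\tau_0=\BO(1/N).\qedhere
\]
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\eps_*>1$ and $\delta>0$, and consider any object lying in a ball $B_{a_0}$. There is a finite union of cubes $D\subset\R^3\setminus B_{a_0}$ such that filling $D$ with the isotropic non-magnetic dielectric of permittivity $\eps_*$ gives an object whose far-field pattern satisfies
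\[
|E^\infty(\hat x;d,E_0)|\le\delta
\]
for all directions $\hat x$ and $d$ and all unit polarisations $E_0$.
\end{theorem}
\begin{proof}
Let $\mathcal K$ be the closure, in the norm $\|\cdot\|_*$, of the set of scattering operators of all objects obtained in this way. It contains the operator $T$ of the uncoated object. The map $\mathcal R_{e,\tau}$ is continuous on the open set where its denominator does not vanish. Applying Theorem~\ref{thm:step} to coated objects, with $a$ large enough to enclose the coating, we deduce that $\mathcal R_{e,\tau}$ maps every element of $\mathcal K$ at which it is defined into $\mathcal K$.

Fix $N$, and let $e_1,\dots,e_{n_N}$ be the basis vectors with $l\le N$. We choose $\tau$ as in Lemma~\ref{lem:schur}, avoiding the finitely many values for which a leading principal minor of $\tau+\Pi_NT\Pi_N$ vanishes. Gaussian elimination gives
\[
T_{N,\tau}=\mathcal R_{e_{n_N},\tau}\circ\dots\circ\mathcal R_{e_1,\tau}(T),
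\]
where the denominators are the ratios of consecutive leading principal minors. So $T_{N,\tau}\in\mathcal K$. Letting $N\to\infty$, we obtain $0\in\mathcal K$, and the theorem follows from \eqref{eq:far}.
\end{proof}

The set $D$ depends on the object. Applying the theorem to a perfectly conducting ball removes this dependence.

\begin{corollary}
For all $\eps_*>1$, $a_0>0$ and $\delta>0$, there is a single arrangement of the dielectric $\eps_*$ around a perfectly conducting sphere of radius $a_0$ for which $\sup|E^\infty|\le\delta$, whatever the sphere contains.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} concerns one frequency and an exactly lossless dielectric. The proof gives no useful bound on the diameter of $D$ or on the size of its cubes, and the resonances that it uses are very narrow. The result is therefore consistent with the bounds for cloaks of a given volume \cite{JGCS} and with the bounds on scattering integrated over frequency \cite{MA}. It shows that a lower bound on the visibility of a coated object at one frequency cannot depend only on the object and on the contrast of the cloak.
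\end{remark}

\end{document}
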